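\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\omc}{\widehat{\omega}}
\newcommand{\bb}{\bar\beta}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Hausdorff dimension and uniform exponents\\ for systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
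We determine the Hausdorff dimension of the set of nondegenerate real
$m\times n$ matrices with uniform exponent $\om$, for every $\om>n/m$, when
$m\ge2$ and $n\ge7$, and also when $2\le m\le n$ and $n\ge3$. It is given by an
explicit formula in three pieces, the last of which is
$m(n-2)+(m+n-1)/\om$ for $\om\ge(m+n-1)/m$. For the other pairs with $m\ge2$ and
$n\ge3$ we determine the dimension for every $\om>1$, and we deduce that the number
$7$ cannot be lowered. This answers, for these parameters, a question of Bugeaud,
Cheung and Chevallier, and replaces by exact values the asymptotic estimates of
Das, Fishman, Simmons and Urba\'nski.
\end{abstract}

\section{Introduction and results}

\subsection{Overview of known results}

Let $A$ be a real $m\times n$ matrix, viewed as a system of $m$ linear forms in $n$
variables. Put $d=m+n$ and write $|\cdot|$ for the supremum norm.

\begin{definition}
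The uniform exponent $\omc(A)$ is the supremum of the $w$ such that
\[
|Aq+p|\le X^{-w},\qquad 0<|q|\le X
\]
can be solved with $(p,q)\in\Z^m\times\Z^n$ for every large $X$.
\end{definition}

By Dirichlet's Theorem, $\omc(A)\ge n/m$, and the matrices with $\omc(A)>n/m$ are
singular. For $d\ge3$ the singular matrices form a set of Hausdorff dimension
$mn-mn/d$. This is due to Cheung \cite{Ch} for pairs, to Cheung and Chevallier
\cite{CC} for vectors, and in general to Kadyrov, Kleinbock, Lindenstrauss and
Margulis \cite{KKLM} (upper bound) and Das, Fishman, Simmons and Urba\'nski
\cite{DFSU} (lower bound).

Some matrices have a large exponent for trivial reasons. To set them aside, let
$h_1(t)\le\dots\le h_d(t)$ be the logarithms of the successive minima of
$\Z^m\times\Z^n$ for the norm $\max\{e^t|Aq+p|,|q|\}$, and put $h_A=(h_1,\dots,h_d)$.

\begin{definition}
The matrix $A$ is degenerate (trivially singular, in the language of \cite{DFSU}) if
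$h_{j+1}-h_j\to\infty$ for some $j$. We let $\Sing^*_{m,n}(\om)$ be the set of
nondegenerate $A$ with $\omc(A)\ge\om$.
\end{definition}

A row or a column is degenerate exactly when it lies in a rational affine hyperplane.
Every nondegenerate matrix belongs to the set $\mathcal M^*$ of matrices such that
$Aq\notin\Z^m$ for all nonzero $q\in\Z^n$, because $A\in\mathcal M^*$ means that
$h_1\to\infty$.

Bugeaud, Cheung and Chevallier \cite[Problem 2]{BCC} asked for the Hausdorff dimension
of the sets of $A\in\mathcal M^*$ with $\omc(A)\ge\om$, or with $\omc(A)=\om$. They proved that
\[
\dim_H\Sing^*_{2,1}(\om)=2(1-\om)\qquad(\sqrt2/2\le\om<1),
\]
and gave upper and lower bounds for $1/2<\om<\sqrt2/2$. Their lower bound was shown to be
sharp in \cite{DFSU}, which settles the case $d=3$. For one form in $n$ variables, the work
of Baker \cite{Ba} and Rynne \cite{Ry} gives the lower bound $n-2+n/\om$.

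For $m,n\ge2$, the best results we know of are also in \cite{DFSU}. The packing dimension of
the level sets of $\omc$ is computed there, while their Hausdorff dimension is estimated at
the two ends of the range. If $(m,n)\ne(2,2)$, it is
\begin{equation}\label{eq:known}
mn-\frac{mn}d-\Theta\Bigl(\sqrt{\om-\tfrac nm}\Bigr)\quad(\om\to\tfrac nm),
\qquad mn-2m+\Theta\Bigl(\frac1\om\Bigr)\quad(\om\to\infty).
\end{equation}
The problem of finding an exact formula is left open in that paper.

\subsection{New results}

From now on $m\ge2$, $n\ge3$ and $n/m<\om<\infty$. Set
\[
\om_1=\frac{(d-1)^2}{md-1},\qquad \om_2=\frac{d-1}m,
\]
so that $\max\{\frac nm,\frac{d-1}{d-2}\}<\om_1<\om_2$, and define the continuous function
\[
\kappa_0(\om)=
\begin{cases}
\Bigl(\dfrac{\sqrt{d\om}+\sqrt{m\om-n}}{1+\om}\Bigr)^2&\text{if }\om\le\om_1,\\[3mm]
\dfrac{(m-1)(d-1)}{d-1-\om}&\text{if }\om_1\le\om\le\om_2,\\[3mm]
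2m-\dfrac{d-1}\om&\text{if }\om\ge\om_2.
\end{cases}
\]
Our first result covers the whole range of exponents.

\begin{theorem}\label{thm:main}
Suppose that $n\ge7$ or that $n\ge m$. Then, for every $\om>n/m$,
\begin{equation}\label{eq:main}
\dim_H\Sing^*_{m,n}(\om)=mn-\kappa_0(\om).
\end{equation}
\end{theorem}

Our second result needs no further condition on $(m,n)$. Put
\[
\eta=m\om-n,\qquad \rho_0=1-\frac\eta{m-1},\qquad
\Gamma(\rho,\ell)=\frac{\rho}{\om+\rho-\ell}\Bigl(m-\frac{\eta+(n-2)\ell}{1-\rho}\Bigr).
\]
We have $\rho_0>0$ exactly when $\om<\om_2$. In that case let $\mathcal R$ be the triangle
\[
\rho\ge0,\qquad \ell\ge0,\qquad (n-1)\ell\le(m-1)(\rho_0-\rho).
\]

\begin{theorem}\label{thm:above}
Let $m\ge2$, $n\ge3$ and $\om>\max\{1,n/m\}$. If $\om<\om_2$, then
\[
\dim_H\Sing^*_{m,n}(\om)=m(n-1)+\max_{\mathcal R}\Gamma .
\]
If $\om\ge\frac{d-1}{d-2}$, then \eqref{eq:main} holds. In particular,
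\[
\dim_H\Sing^*_{m,n}(\om)=m(n-2)+\frac{m+n-1}\om\qquad\text{for }\ \om\ge\frac{m+n-1}m .
\]
\end{theorem}

It follows that the number $7$ in Theorem \ref{thm:main} is best possible.

\begin{corollary}\label{cor:seven}
If $3\le n\le6$ and $m$ is large enough, then $\dim_H\Sing^*_{m,n}(\om)>mn-\kappa_0(\om)$ for
all $\om>1$ close enough to $1$.
\end{corollary}

\begin{remark}\label{rem:level}
We prove the lower bounds for nondegenerate matrices with $\omc(A)=\om$. When $\om>1$, we prove
the upper bounds for all $A\in\mathcal M^*$ with $\omc(A)\ge\om$. Thus both theorems hold for
level sets too, and for $\om>1$ they answer both forms of \cite[Problem 2]{BCC} as it is
stated there.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} identifies the constants in \eqref{eq:known}. They are asymptotically
$2m^2n^{1/2}d^{-3/2}$ and exactly $d-1$.
\end{remark}

\subsection*{Sketch of the proofs}

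We use the variational principle of \cite{DFSU}, which builds on the parametric geometry of
numbers of Schmidt and Summerer \cite{SS} and Roy \cite{Roy}. It expresses the codimension as
the least average cost of a template, that is, of a piecewise linear model $(f_1,\dots,f_d)$
of $h_A$.

The lower bounds come from self-similar templates of ratio $1/\rho$. They are variants of the
standard templates of \cite{DFSU}. The parameter $\ell$ measures a stay in a rational plane, as
does the parameter $b$ in the construction of \cite{BCC}.

The main task is to show that no template is cheaper. As in \cite{KKLM,DFSU}, we compare the
cost with the variation of functions of the successive minima. Such monotonicity alone does not
give the sharp constant, so we combine it with a self-improvement argument. Assume that a
template is too cheap, and take the best constant in a linear lower bound for its cost at the
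times when $f_1=f_2$. A cheap template cannot keep $f_1$ constant for long
(Lemma \ref{lem:conv}). Hence $f_1$ must meet $f_2$ often, and the price of these meetings
improves the best constant, which is absurd. We use this argument first to rule out
$f_1=f_{d-1}$, then to limit the number of coordinates equal to $f_1$, and finally to reach the
exact value. The last step takes different forms for $\om>1$ and for $\om\le1$.

\subsection{Questions and problems}

We do not consider the cases $m=1$ and $n\le2$. Apart from these, our results leave only the
following range untreated.

\begin{problem}
Find $\dim_H\Sing^*_{m,n}(\om)$ when $3\le n\le6$, $m>n$ and $n/m<\om\le1$.
\end{problem}

\section{Definitions and results about templates}

\subsection{The variational principle}

\begin{definition}
A template is a continuous piecewise linear map $f=(f_1,\dots,f_d)$ from a half-line to $\R^d$
such that
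\[
f_1\le\dots\le f_d,\qquad 0\le f_i'\le1,\qquad f_1+\dots+f_d=mt,
\]
and such that $F_j=f_1+\dots+f_j$ is convex with integer slopes on every interval where
$f_j<f_{j+1}$. It is degenerate if $f_{j+1}-f_j\to\infty$ for some $j$.
\end{definition}

Statements about derivatives refer to open intervals on which $f$ is linear. On such an interval
the coordinates split into \emph{blocks} of equal ones. A block of $k$ coordinates has slope $a/k$
with $a$ an integer, and we call $(a,b)=(a,k-a)$ its \emph{type}. Put
\[
c=\sum_{i,j:\ f_i<f_j}(1-f_i')f_j',\qquad C(t)=\int^tc,\qquad
\cost(f)=\limsup_{t\to\infty}\frac{C(t)}t .
\]

\begin{theoremA}[{\cite[Section 4]{DFSU}}]
Every $h_A$ is at bounded distance from a template. Let $\mathcal F$ be a Borel family of
templates which is closed under bounded perturbations. Then the set of $A$ such that $h_A$ is at
bounded distance from a member of $\mathcal F$ has Hausdorff dimension
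$mn-\inf_{f\in\mathcal F}\cost(f)$.
\end{theoremA}

We have rescaled time and added a linear function to the templates of \cite{DFSU}, so that the
extreme slopes $-1/n$ and $1/m$ become $0$ and $1$. The number $c$ is the sum of $ba'$ over all
pairs formed by a block of type $(a,b)$ and a higher block of type $(a',b')$. Thus $mn-c$ is the
local contraction rate of \cite{DFSU}. With our normalization, the Dani correspondence
\cite[Section 3]{DFSU} reads
\begin{equation}\label{eq:dani}
\limsup_{t\to\infty}\frac{h_1(t)}t=\frac1{1+\omc(A)} .
\end{equation}

\subsection{Potentials}

\textbf{Notation.} We write $z_+=\max\{z,0\}$. For a template $f$ we set
\begin{gather*}
x=f_1,\qquad y=t-f_1,\qquad E=C-my,\qquad G_i=\sum_{j>i}(f_j-f_i),\\
G=G_1=my-nx,\qquad H_3=G_3+\dots+G_{d-1},\qquad H=G_2+H_3 .
\end{gather*}
Note that $G_i-G_{i+1}=(d-i)(f_{i+1}-f_i)\ge0$. Unless otherwise stated, $(a,b)$ is the type of
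the lowest block and $k=a+b$ is its size.

A \emph{potential} is a function $P=\sum_{2\le i<j}w_{ij}(f_j-f_i)$ with constant weights
$w_{ij}\in[0,1]$. The terms of $c$ with $i=1$ add up to $b(m-a)/k=my'-ab/k$. Therefore
\begin{equation}\label{eq:basic}
(E-P)'=\sum_{\substack{2\le i<j\\ f_i<f_j}}
\Bigl((1-w_{ij})(1-f_i')f_j'+w_{ij}f_i'(1-f_j')\Bigr)-\frac{ab}k .
\end{equation}
All the terms of the sum are nonnegative. Those with a given $i$ form its $i$-th \emph{row}.

\begin{lemma}\label{lem:mono}
\begin{enumerate}
\item[(i)] If $f_1'\in\{0,1\}$, then $(E-P)'\ge0$ for every potential $P$.
\item[(ii)] If $G>0$, then $(E-G_2-\dots-G_n)'\ge0$.
\item[(iii)] If $k\le n$, then $(E-H)'\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $ab=0$. For (ii) and (iii) we may thus assume $a,b\ge1$. If $b<n$, the rows
$2,\dots,b+1$ have weight $1$ and each is at least $a/k$. If $b=n$, we are in case (ii) and $a<m$.
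The $a$ rows $n+1,\dots,k$ then have weight $0$ and each is at least $b/k$.
\end{proof}

\begin{lemma}\label{lem:rate}
Suppose that $G_2>0$ and $k\le d-2$.
\begin{enumerate}
\item[(i)] If $f_1'\in\{0,1\}$ and the weights of $P$ lie in $[\theta,1-\theta]$, then
\[
(E-P)'\ge\theta\min\{m-f_1',\,n-1+f_1'\}.
\]
\item[(ii)] If $a,b\ge1$, then $(E-H/2)'$ is at least $n(n-1)/k$ when $b=n$, at least $m(m-1)/k$
when $a=m$, and at least $(d-4)/4$ otherwise.
\item[(iii)] Let $|m-n|\le\nu\le d-3$, $P^\pm=(H\pm\nu G_{d-1})/2$ and $w^\pm=(d-2\pm\nu)/2$. Then
\[
(E-P^\pm)'\ge s_0:=\min\Bigl\{\frac{d-4}4,\ w^--\frac{(m-1)(n-1)}{d-2}\Bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $j\ge2$ with $f_j<f_{j+1}$. Let $a_1,b_1$ be the sums of $f_i'$ and of $1-f_i'$ over
$2\le i\le j$, and let $a_2,b_2$ be the same sums over $i>j$. They are integers, and
$(E-P)'\ge\theta(b_1a_2+a_1b_2)$. The last factor is at least $b_1+b_2$ if $a_1a_2\neq0$, and at least
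$a_1+a_2$ otherwise.

(ii) Keeping the pairs $i\le k<j$ in \eqref{eq:basic}, we get the lower bound
\begin{equation}\label{eq:R}
\frac{k-1}{2k}\bigl(b(m-a)+a(n-b)\bigr)-\frac{ab}k .
\end{equation}
If $b=n$, then $m-a\ge2$ and this is at least $n(k-1-a)/k=n(n-1)/k$. The case $a=m$ is symmetric.
Otherwise the large bracket is at least $k+(d-k-2)$, and \eqref{eq:R} is at least
$\frac{k-1}2+\frac{d-k-2}4-\frac k4=\frac{d-4}4$.

(iii) Put $\theta=w^-/(d-2)$ and $m_*=\min\{m,n\}$. Since
\[
(d-2)G_{d-1}=\sum_{i=2}^{d-1}(f_d-f_i)-\sum_{i=2}^{d-2}(f_{d-1}-f_i),
\]
the function $P^\pm$ is a potential with $w_{id}\in\{\theta,1-\theta\}$, $w_{i,d-1}=1-w_{id}$, and all
other weights equal to $1/2$. From $w^-\le m_*-1$ we get
\[
s_0\le\theta(m_*-1)\le\min\{\theta(d-4),\ m_*(m_*-1)/k\}.
\]
So (i) and (ii) give the result unless $a,b\ge1$ and $f_{d-1}<f_d$. In that case $f_d'\in\{0,1\}$.
Keep in \eqref{eq:basic} the pairs $i\le k<j$ and the pair $(d-1,d)$. The resulting expression is affine
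in $f'_{k+1},\dots,f'_{d-1}$, which lie in $[0,1]$ and have a fixed integer sum. It is therefore enough
to bound it when these slopes are $0$ or $1$. If $f'_{d-1}=f'_d$, it equals \eqref{eq:R}. If not, put
$h=ab/k$, so that $\frac12\le h\le\frac{(m-1)(n-1)}{d-2}$. The expression is then at least
\[
\theta k+(d-2-k)\frac{(k-1)\min\{a,b\}}{2k}-h\ \ge\ \theta k+\frac{d-4-k}2\,h .
\]
The right side is at least $(d-4)\min\{\theta,\frac14\}$ for $k\le d-4$. It equals
$\frac12(w^--h)+\frac12\theta(d-4)$ for $k=d-3$, and $w^--h$ for $k=d-2$. Each of these is at least $s_0$.
\end{proof}

\section{A few calculations}\label{sec:calc}

In this section $\om<\om_2$. Put $\gamma_0=\max_{0\le\rho\le\rho_0}\Gamma(\rho,0)$. Let
$\gamma=\max_{\mathcal R}\Gamma$ if $\om>1$, and $\gamma=\gamma_0$ if $\om\le1$. (For $\om>1$ we have
$(m-1)\rho_0<n-1$, so $\ell<1$ on $\mathcal R$.) Finally, set
\[
g=\gamma_0\om,\qquad \kappa=m-\gamma,\qquad \bb=m-\gamma(1+\om),\qquad Q=m-\eta .
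\]

\begin{lemma}\label{lem:calc}
We have $\gamma_0=m-\kappa_0>0$ and
\begin{equation}\label{eq:half}
\gamma_0\ge\frac{m-2\eta}{1+2\om},\qquad \bb\le\eta+\frac m2 .
\end{equation}
If $\om\ge\om_1$, then $\eta>(m-1)^2/m$. If $\om\le\om_1$, then $\kappa_0\le m-1/d$, the maximum
$\gamma_0$ is reached at $\rho=\sqrt{g/\kappa_0}$, and
\begin{gather}
\sqrt{\kappa_0}=\sqrt g+\sqrt\eta,\qquad \sqrt{d\om}=\sqrt g+\om\sqrt{\kappa_0},\qquad
Q=\gamma_0+g+2\sqrt{\eta g},\label{eq:id1}\\
n=(1+\om)\kappa_0-2\sqrt{\eta\kappa_0}=(\om-1)\kappa_0+2g+2\sqrt{\eta g},\label{eq:id2}\\
\bb\le m-\gamma_0(1+\om)=2\sqrt{\eta\kappa_0}-\eta=\eta+2\sqrt{\eta g}
\le\frac n\lambda+\Bigl(\lambda+\frac32\Bigr)\eta\quad(\lambda\ge2).\label{eq:id3}
\end{gather}
\end{lemma}

\begin{proof}
The function $\Gamma(\cdot,0)$ is a strictly concave function divided by a positive affine one, so it is
unimodal on $[0,1)$. We have
\[
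\Gamma(\rho_0,0)=\frac{\rho_0}{\om+\rho_0}=m-\frac{(m-1)(d-1)}{d-1-\om}.
\]
The derivative at $\rho_0$ has the sign of $\frac{d-1}{d-1-\om}-\frac{m-1}\eta$, that is, of $\om-\om_1$.
At $\om=\om_1$ we find $\Gamma(\rho_0,0)=1/d$ and $\eta=d(m-1)^2/(md-1)$. This proves the assertions for
$\om\ge\om_1$, and shows that $\gamma_0\ge1/d$ for $\om\le\om_1$.

Let $\om\le\om_1$, so that $\gamma_0$ is the maximum over $[0,1)$. The inequality
$\Gamma(\rho,0)\le\gamma_0$ can be written $m-\gamma_0\le g/\rho+\eta/(1-\rho)$. The right side has minimum
$(\sqrt g+\sqrt\eta)^2$, at $\rho=\sqrt g/(\sqrt g+\sqrt\eta)$. Hence $z=\sqrt{m-\gamma_0}$ equals
$\sqrt g+\sqrt\eta$. As $g=(m-z^2)\om$, it solves $(1+\om)z^2-2\sqrt\eta\,z=n$, and so $z^2=\kappa_0$. The
identities follow. The last inequality in \eqref{eq:id3} comes from
$2\sqrt{\eta g}\le\lambda\eta+g/\lambda$ and $g\le m\om=n+\eta$.

For the first part of \eqref{eq:half}, take $\rho=1/2$ if $\rho_0\ge1/2$. Otherwise take $\rho=\rho_0$ and
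use $m-2\eta=2\rho_0-(m-2)(1-2\rho_0)\le2\rho_0$. The second part follows from the first and from $\gamma_0>0$.
\end{proof}

\begin{lemma}\label{lem:equal}
We have $\gamma=\gamma_0$ if $n\ge\min\{m,7\}$ or if $\om\ge\frac{d-1}{d-2}$.
\end{lemma}

\begin{proof}
Let $\om>1$ and $(\rho,\ell)\in\mathcal R$. Put $\beta=(\eta+(n-2)\ell)/(1-\rho)$ and
$r=\rho\om/(\om-\ell)$. Then $r\le\rho_0$, because $(m-1)\rho_0<n-1$, and
\[
\Gamma(\rho,\ell)=\frac{r(m-\beta)}{\om+r},\qquad
\bigl(\beta(1-r)-\eta\bigr)(\om-\ell)=\bigl(\eta+(n-2)\om-\beta\bigr)\ell .
\]
If $\beta\le\eta+(n-2)\om$, this gives $\Gamma(\rho,\ell)\le\Gamma(r,0)$. Otherwise
$m-\beta<j:=2-(d-2)(\om-1)$, and it suffices to prove
\begin{equation}\label{eq:j}
j\,\Gamma(\rho_0,0)\le\gamma_0 .
\end{equation}
This is clear if $j\le1$, that is, if $\om\ge\frac{d-1}{d-2}$. So let $1<j<2$. Then $\om<\om_1$ and $m\ge n$.

If $n\ge7$, then $Q=n-m(\om-1)\ge5+j$, and $Q\le2\sqrt{g\kappa_0}$ by \eqref{eq:id1}. Hence
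\[
\gamma_0\bigl((m-1)\om+Q-1\bigr)\ge gm\ge Q^2/4\ge(Q+1)(Q-1)/4\ge j(Q-1).
\]
As $Q-1=(m-1)\rho_0$, this is \eqref{eq:j}.

If $m=n$, then $j=2-2(m-1)\eta/m$ and $\eta<3/4$. With $\rho=1-\eta/(m-2)$ we have
$\gamma_0\ge2\rho/(\om+\rho)$. For $m\ge4$ this implies \eqref{eq:j}, since $j/2\le\rho\le\rho_0\le1$. For $m=3$,
\[
\frac{2\rho}{\om+\rho}-j\,\Gamma(\rho_0,0)=\frac{\eta(3-4\eta)(5-\eta)}{(3-\eta)(12-\eta)}\ge0 .\qedhere
\]
\end{proof}

The next lemma drives the self-improvement argument.

\begin{lemma}\label{lem:conv}
Let $\beta\ge0$ and $0\le r\le1$ satisfy
\begin{equation}\label{eq:conv}
\beta r+(m-1)(r-\rho_0)_+<\kappa r-\gamma\om,
\end{equation}
and put $r_1=\gamma\om/(\kappa-\beta)$. Then $0<r_1<r$ and $\beta(1-r_1)\le\eta$. In particular
$\beta(1-r)<\eta$. Moreover $r_1\le\rho_0$ if $\beta\ge1$.
\end{lemma}

\begin{proof}
Clearly $0<r_1<r$. If $\beta\ge1$, then $\kappa-\beta<m-1$, so \eqref{eq:conv} remains true with
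$\min\{r,\rho_0\}$ in place of $r$, and $r_1\le\rho_0$. If $r_1\le\rho_0$, then
$\Gamma(r_1,0)\le\gamma=r_1(m-\beta)/(\om+r_1)$, which means that $\beta(1-r_1)\le\eta$. If $r_1>\rho_0$, then
$\beta<1$ and $\beta(1-r_1)\le1-\rho_0\le\eta$.
\end{proof}

The last lemma is needed only in Section \ref{sec:below}.

\begin{lemma}\label{lem:num}
Let $\om\le1$, $n\ge7$, $\max\{\eta,3+\eta/2\}\le\beta\le\bb$ and $j=m-2-\beta>0$. Put
\[
J=\max\{1,j\},\qquad p=\beta-\eta,\qquad q=\bb-\beta .
\]
If $0\le\delta\le q/g$, then $\eta-p\delta\ge0$. If moreover $J+2\le k\le d-1$, then
\[
(k-2)(\eta-p\delta)+(d-k)j\delta\ge\min\{p,J\eta\}.
\]
\end{lemma}

\begin{proof}
Put $v=p-q$. Since $\om\le1$, we have $m>n$, $d\ge15$ and $\gamma\ge g$. Lemma \ref{lem:calc} gives
\[
\eta g=\frac{(p+q)^2}4=\frac{v^2}4+pq,\qquad 2g+p+q\ge7,\qquad j+2=q+\gamma+g\ge q+2g,\qquad d\ge4g .
\]
The first assertion follows, and also $p+j\ge5$. The second assertion is affine in $\delta$ and is clear
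for $\delta=0$. For $\delta=q/g$ it reads
\[
(k-2)\frac{v^2}4+(d-k)jq\ge\min\Bigl\{pg,\ J\Bigl(\frac{v^2}4+pq\Bigr)\Bigr\},
\]
and it suffices to check the two extreme real values of $k$.

\textbf{Case 1: $k=J+2$.} We are done if $(d-k)j\ge Jp$. This holds for $j\ge1$, since then $d-k=n+\beta$.
So let $j<1$ and $p>(d-3)j$. Then $p>4$ and $g<3/2$, so $\eta>8/3$ and $m=\eta+p+j+2>9$. Thus $d\ge17$ and
\[
p\ge\max\{5-j,14j\}\ge4+2j\ge4g+2q .
\]
It follows that $v^2\ge p(p-2q)\ge4pg$.

\textbf{Case 2: $k=d-1$.} Put $D=(d-3)/4\ge\max\{3,4g/5\}$. We show that $Dv^2+jq\ge g(v+q)$. If
$g+q\le2$, then $v\ge3$ and $Dv^2\ge9v\ge g(v+q)$. If $g+q>2$, it is enough to prove
\[
Dv^2-gv+(g+q-2)q\ge0 .
\]
This is clear unless $0<v<5/4$, in which case $g+q>23/8$. If $q<1$, we get $p<9/4$, $g>15/8$ and
$\eta<3/2$, contrary to $p+\eta/2\ge3$. So $q\ge1$ and
\[
(g+q-2)q\ge\max\{7/8,\,g-1\}\ge5g/16\ge g^2/(4D)\ge gv-Dv^2 .\qedhere
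\]
\end{proof}

\section{Upper bound for the Hausdorff dimension: tools}

The upper bounds follow from the next proposition, which is proved in this section and the next one.

\begin{proposition}\label{prop:upper}
Let $f$ be a template such that $x\to\infty$ and $y\ge\om x$ for all large $t$.
\begin{enumerate}
\item[(a)] If $\om>1$, then $\cost(f)\ge\min\{2m-(d-1)/\om,\ \eta+m-1\}$.
\item[(b)] If $1<\om<\om_2$, then $\cost(f)\ge\kappa$.
\item[(c)] If $\om\le1$, $n\ge7$ and $f$ is nondegenerate, then $\cost(f)\ge\kappa$.
\end{enumerate}
\end{proposition}

We fix such a template and consider only large times. Put $\xi=y/\om$. Then
\begin{equation}\label{eq:xi}
x\le\xi,\qquad G\ge\eta\xi\ge\eta x>0,\qquad \sum_{j\ge2}(f_j-\xi)=(m-1)(x-\rho_0\xi).
\end{equation}
As $n\ge3$, Lemma \ref{lem:mono} (ii) gives
\begin{equation}\label{eq:apriori}
E\ge G_2+G_3-O(1).
\end{equation}

A time is \emph{$k$-fold} if $f_1=f_k$; at such a time $G_1=\dots=G_k$. The $2$-fold times are called
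\emph{meetings}. An \emph{excursion} is the closure $[t_0,t_1]$ of a component of $\{f_1<f_2\}$. By
convexity it has a \emph{corner} $u$, such that $x$ is constant on $[t_0,u]$ and $y$ is constant on
$[u,t_1]$. Excursions are bounded because $x$ and $y$ tend to infinity. Note that
\begin{equation}\label{eq:corner}
f_2(u)\le f_2(t_1)=x(t_1)\le\xi(u).
\end{equation}

\subsection{Slow times}

A time is \emph{slow} if the left derivative of $F_2$ at that time is less than $1$.

\begin{lemma}\label{lem:slow}
For every large slow time $v$ there is a meeting $t_0$ with $x(t_0)=x(v)$ and
\[
E(v)-G_2(v)\ge E(t_0)-G_3(t_0).
\]
If $\om>1$, there are arbitrarily large slow times at which $G_2\ge(m-1)(x-\rho_0\xi)_+$.
\end{lemma}

\begin{proof}
Let $\tau\le v$ be the last time at which $f_2=f_3$. By convexity $F_2$ is constant on $[\tau,v]$, and hence
so are $f_1$ and $f_2$. (As $F_2\to\infty$, the same argument shows that $\tau$ exists.) Let $t_0\le\tau$ be the
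last meeting. If $t_0<\tau$, then $f_1<f_2$ on $(t_0,v]$ and the left derivative of $f_1$ at $v$ is less than $1$.
So in all cases $f_1$ is constant on $[t_0,v]$. Now apply Lemma \ref{lem:mono} (i) to $G_3$ on $[t_0,\tau]$ and to
$G_2$ on $[\tau,v]$, and use $G_2(\tau)=G_3(\tau)$.

Let $\om>1$ and let $t$ be a large meeting. Let $v\le t$ be the first time at which $y-f_2$ reaches its maximum
over the times up to $t$. Then
\[
y(v)-f_2(v)\ge(\om-1)f_2(t)\ge(\om-1)f_2(v).
\]
Thus $v$ is large and $f_2(v)\le\xi(v)$. It is slow because $(y-f_2)'=1-F_2'$. We conclude by \eqref{eq:xi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper} (a)]
By \eqref{eq:apriori}, we have $E-G_3\ge\eta x-O(1)$ at meetings. At the slow times provided by the second part of
Lemma \ref{lem:slow}, we therefore have
\[
C+O(1)\ge my+\eta x+(m-1)(x-\rho_0\xi)=\Bigl(2m-\frac{d-1}\om\Bigr)y+(\eta+m-1)x .\qedhere
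\]
\end{proof}

\subsection{Self-improvement}

Until the end of Section \ref{sec:below} we assume that we are in case (b) or (c) and that $\cost(f)<\kappa$.
So there is $\eps>0$ such that, for large $t$,
\begin{equation}\label{eq:H}
E\le\kappa x-\gamma y-\eps t\le\bb x-\eps t .
\end{equation}
By \eqref{eq:apriori} and \eqref{eq:H}, the ratios of $x$, $y$ and $t$ are bounded. Hence so is the ratio of the
endpoints of an excursion.

We write $X\gtrsim Y$ for $X\ge Y-o(t)$, and $X\succ Y$ if $X\ge Y+\eps't$ for some fixed $\eps'>0$. Both relations
refer to $t\to\infty$ in the set of times under consideration.

\begin{lemma}\label{lem:improve}
Let $M=s_1x+s_2y$ with $s_1,s_2\ge0$. Let $P$ be a potential such that $0\le P-wG_2\le H_3$ for some $w\in[0,1]$, and
put $U=E-P-M$. Suppose that $U\gtrsim0$ at meetings, and that $U'>0$ at all large times with $G_2>0$. Then
$U\succ0$ at meetings.
\end{lemma}

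\begin{proof}
It is enough to show that, for a small $\eps'>0$, the function $\min\{U-\eps't,0\}$ is eventually nondecreasing on the
set of meetings. As $U'$ takes finitely many values, we may assume that $U'\ge\eps'$ whenever $G_2>0$. This deals with the
intervals of meetings, and with the excursions on which $G_2>0$.

Consider an excursion $[t_0,t_1]$ which contains a time $\tau$ with $G_2(\tau)=0$. We show that $U(t_1)\succ0$. Let $x$ and
$\xi$ denote the values at the corner $u$, and put $\beta=s_1+s_2\om+w\eta$. Then $E(t_0)\gtrsim\beta x$. By
Lemma \ref{lem:mono} (i), the functions $E$, $E-G_2$ and $E-H$ are nondecreasing on the excursion. If $\tau\le u$, then
$E(u)\ge E(t_0)+G_2(u)$. If $\tau\ge u$, then $f_d(u)\le f_2(\tau)\le\xi$. In both cases \eqref{eq:xi} and
\eqref{eq:corner} give
\[
E(u)\gtrsim\beta x+(m-1)(x-\rho_0\xi)_+ .
\]
By \eqref{eq:H}, the number $r=x/\xi$ stays in a compact set on which \eqref{eq:conv} holds. Lemma \ref{lem:conv} yields
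$\beta x\succ(\beta-\eta)\xi$. Finally $E(t_1)\ge E(\tau)+H(t_1)$, so that
\[
U(t_1)\gtrsim\beta x+(1-w)G(t_1)-M(t_1)\ge\beta x-(\beta-\eta)\xi\succ0 .\qedhere
\]
\end{proof}

\subsection{The $(d-1)$-fold times}

Lemma \ref{lem:rate} says nothing when $k=d-1$. We now exclude this case.

\begin{lemma}\label{lem:top}
The set of $(d-1)$-fold times is bounded.
\end{lemma}

\begin{proof}
Assume the contrary. At these times $x+G=f_d\le t+O(1)$, so $(m-1)y\le nx+O(1)$. This is impossible if $m>n$ and $\om>1$.
Hence either $m\le n$, or we are in case (c). In both cases $\kappa=\kappa_0$.

\textbf{Step 1: choice of constants.} We use the notation of Lemma \ref{lem:rate} (iii), with $\nu=\max\{1,n-m\}$ if
$m\le n$ and $\nu=\max\{2,m-n\}$ if $m>n$. Note that $w^-\le n-1\le w^+$. Put
\[
Z=\bb-(n-1)\eta,\qquad B=(n-\kappa)_+(1+\eta).
\]
We claim that
\begin{equation}\label{eq:claims}
Z<\nu\eta+2\sqrt{\nu\eta B},\qquad \frac{\bb-w^+\eta}{1+\om}\le s_0 .
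\end{equation}

Let $m\le n$. Then $B\ge\gamma_0\frac nm(1+\eta)\ge g$. If $\om\le\om_1$, then \eqref{eq:id3} gives $Z<2\sqrt{\eta g}$ and
$Z\le\kappa_0/n\le(m-1/d)/n$. If $\om\ge\om_1$, then $\eta>m/4$ and \eqref{eq:half} gives $Z<(4-n)m/4$, which is less than both
$\eta$ and $(m-1/d)/n$. This proves the first claim. For the second, it remains to see that $m(m-1/d)/(nd)\le s_0$. Here
$s_0=\min\{\frac{d-4}4,\frac{(m-1)^2}{d-2}\}$ if $m<n$, and $s_0=\frac{d-4}4$ if $m=n$. For $m\ge3$ we have $s_0\ge m/d$. For
$m=2$ and $n\ge4$ we have $s_0=1/n$. For $(m,n)=(2,3)$ the inequality is $6/25\le1/4$.

Let $m>n\ge7$ and $\om\le1$. Put $\zeta=2\om^{-1}\sqrt{\eta/\kappa}$. As $n+\nu\ge m$ and $m\om>4$, \eqref{eq:id3} gives
\[
Z-\nu\eta\le2\sqrt{\eta\kappa}-m\eta<2\sqrt{\eta\kappa}\,(1-\zeta).
\]
By \eqref{eq:id2}, $n-\kappa=\kappa\om(1-\zeta)$. Since $\nu\ge m/n>1/\om$, we get $\nu B\ge\kappa(1-\zeta)_+^2$, and the first claim
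follows. Next $w^+\ge m-1$, so \eqref{eq:id3} with $\lambda=m-5/2$ bounds the quotient in \eqref{eq:claims} by $2n/d<1$. On the other
hand $s_0\ge\min\{2,(n-1)^2/d\}$. This proves the second claim.

\textbf{Step 2: a potential with a switch.} We have $f_{d-1}=f_d$ at arbitrarily large times. Otherwise $f_d$ is eventually
concave with integer slopes, and its slope is $1$ because it is unbounded. If $m\le n$, this gives $c\ge n>\kappa$, which is
excluded. In case (c), let $j$ be the least index with $t-f_j$ bounded. Then $j>1$ and $f_j-f_{j-1}\to\infty$, which is also excluded.

For each component $I$ of $\{f_{d-1}<f_d\}$ containing $(d-1)$-fold times, let $t_2$ and $t_3$ be the first and the last of them.
Delete $(t_2,t_3)$ from the time axis; if $t_2=t_3$, count this time twice. Put $P=P^-$ from $t_3$ to the end of $I$, and $P=P^+$ at all the
other remaining times. The two potentials agree at the end of $I$, and $P^\pm=w^\pm G$ at $(d-1)$-fold times.

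On $I$ we have $c\ge nf_d'$, so $K=C-nf_d$ is nondecreasing. At $(d-1)$-fold times $K=E-(n-1)G$. Hence
$(E-P)(t_3)\ge K(t_3)\ge K(t_2)\ge(E-P)(t_2)$. Together with Lemma \ref{lem:rate} (iii), this shows that $E-P$ is nondecreasing.
Therefore the lower limit $s$ of $(E-P)/t$ along the remaining meetings is nonnegative. Applying \eqref{eq:H} at the times $t_2$, we get
\[
s(1+\om)+w^+\eta<\bb,
\]
so $s<s_0$ by \eqref{eq:claims}.

Put $U=E-P-st$. Both $P^\pm$ satisfy the condition of Lemma \ref{lem:improve} with $w=1/2$. Since $t_2$ and $t_3$ are meetings, the proof
of that lemma shows that $\min\{U-\eps't,0\}$ is nondecreasing along the meetings between two consecutive deleted intervals. If we prove that
$U(t_3)\succ0$, then $U\succ0$ at all remaining meetings, which contradicts the definition of $s$.

\textbf{Step 3: crossing a deleted interval.} Put
\[
\beta=s(1+\om)+(w^+-n+1)\eta\in[0,Z),\qquad X=\frac{f_d(t_3)}{1+\eta},\qquad r=\frac{x(t_2)}X .
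\]
At $t_3$ we have $f_d=x+G$, whence $x\le X$, $G\ge\eta X$ and $mt_3=f_d+(d-1)x\le m(1+\om)X$. In particular $r\le1$. Since
$K(t_2)\gtrsim\beta rX$, we obtain
\[
U(t_3)=K(t_3)+(n-1-w^-)G(t_3)-st_3\gtrsim\bigl(\nu\eta-\beta(1-r)\bigr)X .
\]
If $B=0$, then $\beta<Z<\nu\eta$ and we are done.

Let $B>0$. By concavity, $f_d$ has slope $1$ on some $[t_2,v]$ and is constant on $[v,t_3]$. As
$t_2-f_d(t_2)=(y-G)(t_2)\le(\om-\eta)rX$, we have $v\le(1+\eta)X+(\om-\eta)rX$. Moreover $\kappa(\om-\eta)=Z+B$. So the inequality
$K(t_2)+nf_d(v)\le C(v)\le\kappa v$ gives
\[
\beta r+B\le(Z+B)r+o(1),\qquad\text{whence}\qquad \beta(1-r)\le\frac{\beta(Z-\beta)}{Z-\beta+B}+o(1).
\]
The last fraction is less than $\nu\eta$, because \eqref{eq:claims} gives
$(\beta-\nu\eta)(Z-\beta)\le\frac14(Z-\nu\eta)_+^2<\nu\eta B$. Thus $U(t_3)\succ0$.
\end{proof}

From now on $k\le d-2$ at all large times. In particular $E-H/2$ is eventually nondecreasing, by Lemma \ref{lem:rate}.

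\section{Upper bound for the Hausdorff dimension: proofs}

\subsection{Exponents greater than one}

In this subsection $1<\om<\om_2$.

\begin{lemma}\label{lem:start}
At meetings we have $E\gtrsim(\bb-\eta)x+G_3$. Consequently the set of $3$-fold times is bounded.
\end{lemma}

\begin{proof}
The second assertion follows from the first and \eqref{eq:H}. By \eqref{eq:apriori} we may assume that $2\eta<\bb$.

If $m>n$, this assumption restricts $m$. Indeed $\eta<m/2<(m-1)^2/m$, so $\om<\om_1$. Then \eqref{eq:id3} gives $\eta<4g$, and
\eqref{eq:id2} gives $n>3\eta/2$. Hence $m<n+\eta<5n/3$, and so $m\le2n-2$.

We choose below a potential $P=w_2G_2+w_3H_3$ with $0<w_3\le1$, such that the lower limit $s$ of $(E-P)/t$ along meetings is nonnegative and satisfies
\begin{equation}\label{eq:goal}
s(1+\om)+(w_2+w_3)\eta\ge\bb .
\end{equation}
This is enough. Indeed, it gives $E\gtrsim\bb x+w_3(G_3-\eta x)$ at meetings. By \eqref{eq:H} we then have $G_3<\eta x$, so we may replace $w_3$ by $1$.
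Note that, by Lemma \ref{lem:improve}, we cannot have $(E-P)'>s$ at all large times with $G_2>0$.

\textbf{Case 1: $n\ge4$.} Take $P=H/2$. If \eqref{eq:goal} fails, then \eqref{eq:half} gives
\[
s<\frac m{2(1+\om)}<\frac m4\le\min\Bigl\{\frac{m-1}2,\frac{n-1}2,\frac{d-4}4\Bigr\}.
\]
If $m\le n$, we also have $s<m^2/(2d)\le m(m-1)/k$. If $m>n$ and there are arbitrarily large $k$-fold times, then \eqref{eq:H} and
\eqref{eq:id3} give
\[
2s\le\bb-\frac{k-1}2\eta\le2\sqrt{m\eta}-\frac{k+1}2\eta\le\frac{2m}{k+1},
\]
so $s<n(n-1)/k$. By Lemma \ref{lem:rate}, $(E-P)'>s$ at all large times with $G_2>0$, a contradiction.

\textbf{Case 2: $n=3$.} Then $m\le4$. Take $w_2=2/3$, with $w_3=1/3$ if $m=2$ and $w_3=2/3$ otherwise. The first inequality of \eqref{eq:half} gives
\begin{align*}
\bb&\le\frac{3+6\eta+\eta^2}{4+\eta}\le\frac{5+7\eta}6&&(m=2,\ \eta<1),\\
\bb&\le\frac{9+15\eta+2\eta^2}{9+2\eta}\le\frac{6+9\eta}6&&(m=3),\\
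\bb&\le\frac{6+9\eta+\eta^2}{5+\eta}\le\frac{7+9\eta}6&&(m=4,\ \eta>1).
\end{align*}
As $m(1+\om)=d+\eta$, inequality \eqref{eq:goal} will follow from $s\ge m/6$. It thus suffices to check that $(E-P)'\ge m/6$ at large times with
$G_2>0$. If $ab=0$, this is Lemma \ref{lem:rate} (i). If $a,b\ge1$, put $W=w_2+(k-2)w_3$. By \eqref{eq:basic},
\[
(E-P)'\ge\frac{(k-1-W)\,b(m-a)+Wa(3-b)-ab}k,
\]
and the right side takes the following values.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
(a,b)&(1,1)&(1,2)&(2,1)&(1,3)&(2,2)&(3,1)&(2,3)&(3,2)&(4,1)\\ \hline
m=2&\frac13&\frac13&\frac23\\
m=3&\frac12&\frac23&\frac43&\frac34&\frac12&\frac94\\
m=4&\frac23&\frac{10}9&\frac{14}9&\frac32&1&\frac52&\frac25&\frac{14}{15}&\frac{52}{15}
\end{array}
\]
All entries are positive, so $E\gtrsim P$. The only entry below $m/6$ has $m=4$ and $k=5$. At $5$-fold times we would have
$E\gtrsim\frac83\eta x\ge\bb x$, so this entry does not occur at large times.
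\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper} (b)]
Let $\beta$ be the lower limit of $(E-G_3)/x$ along meetings. By \eqref{eq:apriori}, \eqref{eq:H} and Lemma \ref{lem:start},
$\max\{\eta,\bb-\eta\}\le\beta<\bb$. By Lemma \ref{lem:slow},
\begin{equation}\label{eq:slow}
E\gtrsim\beta x+G_2\qquad\text{at slow times.}
\end{equation}
By \eqref{eq:H} and the second part of that lemma, \eqref{eq:conv} has a solution $r$. So Lemma \ref{lem:conv} applies to
$r_1=\gamma\om/(\kappa-\beta)$. Define $\mu_1,\mu_2\ge0$ and $\Lambda$ by
\[
\mu_1=\min\Bigl\{\frac{\beta-\eta}\om,\,n-2\Bigr\},\qquad \mu_1\om+\mu_2(\om-1)=\beta-\eta,\qquad
\Lambda=\mu_1y+\mu_2(y-f_2),
\]
and put $V=E-\Lambda-G_2-G_3$.

\textbf{Step 1: $V\succ0$ at slow times.} By \eqref{eq:slow} and $G_3\le G_2$, it suffices to show that $\beta x\succ\Lambda+G_2$. By homogeneity we take $x=1$.
Through the relation $(d-1)f_2=my+m-1-G_2$, we view $\Lambda+G_2$ as an affine function of $(y,G_2)$. Its slope in $G_2$ is at least $1$. By \eqref{eq:H} and
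\eqref{eq:slow}, the point $(y,G_2+\eps/2)$ lies in the triangle with vertices
\[
(\om,0),\qquad(\om,\bb-\beta),\qquad(\om/r_1,0).
\]
So it is enough to check that $\Lambda+G_2\le\beta$ at these vertices. At $(\om,\eta)$ we have $f_2=1$ and $\Lambda+G_2=\beta$. Since $\bb-\beta\le\eta$, this
settles the first two.

Consider the third vertex. If $\mu_2=0$, then $\Lambda=(\beta-\eta)/r_1\le\beta$ by Lemma \ref{lem:conv}. If $\mu_2>0$, then $\beta>1$. Hence $r_1\le\rho_0$,
which means that $f_2\le y/\om$. Define $\rho>0$ and $\ell$ by $\rho y=\om-\ell$ and $\rho f_2=1-\ell$. Then $\ell\ge0$, and $G_2=0$ becomes
$(n-1)\ell=(m-1)(\rho_0-\rho)$. Thus $(\rho,\ell)\in\mathcal R$. As $\beta=\kappa-\gamma y$, we have
\[
\Gamma(\rho,\ell)\le\gamma=\frac{\rho(m-\beta)}{\om+\rho-\ell},
\]
that is, $\beta(1-\rho)\le\eta+(n-2)\ell$. Therefore $\rho\Lambda=\beta-\eta-(n-2)\ell\le\rho\beta$.

\textbf{Step 2: $V'\ge0$ when $F_2'\ge1$.} Here $(y-f_2)'\le0$, so it suffices to show that $(E-G_2-G_3)'\ge(n-2)y'$. If $y'=0$, use
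Lemma \ref{lem:mono} (i). If $y'=1$, then $f_2'=1$ and the second row of \eqref{eq:basic} equals $n-1$. Otherwise $(a,b)=(1,1)$ by Lemma \ref{lem:start}.
Then $y'=ab/k=1/2$ and the second row equals $(n-1)/2$.

\textbf{Step 3.} Let $t$ be a large meeting and $v\le t$ the last slow time. Then $y-f_2$ is nonincreasing on $[v,t]$, so $v\ge(\om-1)x(t)$. By Steps 1 and 2,
$V(t)\ge V(v)$ and $V\succ0$ at meetings. But $\Lambda+G_2\ge\beta x$ at meetings. Hence $E-G_3\succ\beta x$, contrary to the definition of $\beta$.
\end{proof}

\subsection{Exponents at most one}\label{sec:below}

In this subsection $\om\le1$ and $m>n\ge7$. Put $\sigma=\max\{7/2,\,3(1+\om)\}$.

\begin{lemma}\label{lem:start2}
At meetings we have $E\gtrsim\sigma x+H/2$ and $E\gtrsim H$.
\end{lemma}

\begin{proof}
Suppose that $E\gtrsim\sigma'x+H/2$ at meetings, and that there are arbitrarily large $k$-fold times for some $k\ge n+1$. Then
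$\sigma'+\frac{k-1}2\eta<\bb$, and \eqref{eq:id3} with $\lambda=(k-4)/2$ gives
\begin{equation}\label{eq:big}
\sigma'<\frac{2n}{k-4}\le\min\Bigl\{\frac72,\frac{n(n-1)}k\Bigr\}.
\end{equation}

Let $M=st$ if $\om\ge1/6$ and $M=sx$ if $\om<1/6$, where $s\ge0$ is the largest number such that $E\gtrsim M+H/2$ at meetings. If the first assertion fails, then
$s<3$ in the first case and $s<7/2$ in the second. We check that $(E-H/2)'>M'$ at large times with $G_2>0$, which contradicts Lemma \ref{lem:improve}.

If $ab=0$, use Lemma \ref{lem:rate} (i). Let $a,b\ge1$. If $b=n$ or $a=m$, then $k\ge n+1$, and we use Lemma \ref{lem:rate} (ii) and \eqref{eq:big} with $\sigma'=s$.
Otherwise we need $s<(d-4)/4$. This is clear if $\om<1/6$, as then $m>42$, and also if $\om\ge1/6$ and $d\ge16$. If $(m,n)=(8,7)$, then $\eta\le1$ and
\eqref{eq:half} gives $s(1+\om)\le\bb-\eta/2\le9/2$, so $s\le12/5<11/4$.

This proves the first assertion. Now \eqref{eq:big} with $\sigma'=\sigma$ shows that $k\le n$ at all large times, and Lemma \ref{lem:mono} (iii) gives the second.
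\end{proof}

An \emph{ascent} is a maximal interval $[u,t_1]$ on which $f_1'=1$. Its right endpoint is a meeting, by convexity. Let $\mathcal N$ be the set of times which are not interior
to an ascent. A time of $\mathcal N$ is a meeting, or lies between the beginning and the corner of an excursion. By Lemmas \ref{lem:start2} and \ref{lem:mono} (i),
\begin{equation}\label{eq:AP}
E\gtrsim\eta x+H_3\qquad\text{and}\qquad E\gtrsim\Bigl(\sigma+\frac\eta2\Bigr)x+\frac{H_3}2\qquad\text{on }\mathcal N .
\end{equation}

\begin{lemma}\label{lem:m-2}
We have $E\gtrsim(m-2)x$ on $\mathcal N$.
\end{lemma}

\begin{proof}
Suppose that the lower limit of $E/x$ along $\mathcal N$ is less than $m-2$. By \eqref{eq:H}, we can choose $\beta<m-2$ slightly larger than this lower limit, such that
\begin{equation}\label{eq:slack}
\beta x\le\kappa x-\gamma y\qquad\text{at all large times of }\mathcal N .
\end{equation}
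By \eqref{eq:AP} and \eqref{eq:slack}, Lemma \ref{lem:num} applies to $\beta$. We keep its notation $j,J,p,q$. We shall show that $U=E-\beta x\gtrsim0$ on $\mathcal N$, which is a
contradiction.

\textbf{Step 1.} On $\mathcal N$, and for $\Delta\ge0$,
\begin{equation}\label{eq:imp}
H_3\ge\min\{p,J\eta\}x+2\Delta\qquad\text{implies}\qquad U\gtrsim\Delta .
\end{equation}
If $p\le J\eta$, use the first inequality of \eqref{eq:AP}. Let $p>J\eta$. Since $\gamma(1+\om)\le j+2\le3J$, we have $4g\le12J\om/(1+\om)\le J\sigma$. Thus
$p^2\le4\eta g\le J\eta\sigma<p\sigma$, so $\beta<\sigma+\eta$, and the second inequality of \eqref{eq:AP} applies.

\textbf{Step 2.} On an interval of linearity contained in $\mathcal N$, either $U'\ge0$ or $U\gtrsim0$. Indeed, we have $b\ge1$ there. If $k\le j+2=m-\beta$, then
\[
E'\ge b(m-a)-\frac{mb}k=\frac bk\bigl(m(k-1)-ka\bigr)\ge\frac ak(m-k)\ge\beta x' .
\]
If $k>j+2$, then $H_3\ge(k-2)G\ge J\eta x$, and \eqref{eq:imp} applies.

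\textbf{Step 3.} For an ascent $[u,t_1]$, either $U(t_1)\ge U(u)$ or $U(t_1)\gtrsim0$. To see this, write $x=x(u)$ and $x_1=x(t_1)=(1+\delta)x$. As $y(u)\ge\om x_1$,
\eqref{eq:slack} gives $\delta\le q/g$.

Let $z(t)$ be the height of the lowest block of slope less than $1$. The function $z$ is nondecreasing. Indeed, at a break point, the coordinates lying strictly below the left limit
of $z$ have left derivative $1$, and by convexity of their sum they have right derivative $1$. Hence $z\le x_1$ during the ascent, and $E'=c\ge\sum_{f_i>x_1}f_i'$. Put
\[
\Psi=\sum_i(f_i(u)-x_1)_+,\qquad N=\sum_i(x_1-f_i(u))_+ .
\]
Integrating, and using $\Psi-N=mu-dx_1$, we get
\[
E(t_1)-E(u)\ge G(t_1)-\Psi=m\delta x-N .
\]
So $U(t_1)\ge U(u)-\Delta$, where $\Delta=N-(j+2)\delta x$. We may assume that $\Delta>0$. Since $G(t_1)\ge\eta x_1$, the last equality gives
\[
\Psi\ge(\eta-p\delta)x+\Delta>0 .
\]
Let now $k$ be the number of indices with $f_i(u)\le x_1$. Then $k\le d-1$ because $\Psi>0$, and $k>j+2$ because $N\le k\delta x$. Thus $k\ge J+2$. Keeping in $H_3(u)$ the pairs
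$3\le i\le k<i'$, we find
\begin{align*}
H_3(u)&\ge(k-2)\Psi+(d-k)(N-2\delta x)\\
&\ge\bigl((k-2)(\eta-p\delta)+(d-k)j\delta\bigr)x+(d-2)\Delta .
\end{align*}
By Lemma \ref{lem:num} and \eqref{eq:imp}, $U(u)\gtrsim\Delta$. Hence $U(t_1)\gtrsim0$.

By Steps 2 and 3, for every $\eps'>0$ the function $\min\{U+\eps't,0\}$ is eventually nondecreasing on $\mathcal N$. So $U\gtrsim0$ on $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper} (c)]
As $f$ is nondegenerate, there are arbitrarily large times $\tau$ with $f_3(\tau)-f_2(\tau)=O(1)$. We claim that there are arbitrarily large $u\in\mathcal N$ at which
\begin{equation}\label{eq:last}
E\gtrsim\eta x+\sum_{i\ge2}(f_i-\xi)=\eta x+(m-1)(x-\rho_0\xi).
\end{equation}
If $\tau$ lies in an ascent, let $u$ be the beginning of that ascent. If $\tau$ is a meeting in $\mathcal N$, let $u=\tau$. In both cases $f_3(u)\le\xi(u)+O(1)$, so the sum is at most
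$G_3(u)+O(1)$ and \eqref{eq:AP} applies. In the remaining case $\tau$ lies in an excursion, before its corner $u$. Then
$E(u)-G_2(u)\ge E(\tau)-G_2(\tau)\gtrsim\eta x$ by Lemma \ref{lem:mono} (i) and \eqref{eq:AP}, and we use \eqref{eq:corner}. This proves the claim.

Let $r=x/\xi$ at a large such $u$. Comparing \eqref{eq:H} with Lemma \ref{lem:m-2} and with \eqref{eq:last}, we get
\begin{equation}\label{eq:two}
\gamma(\om+r)<2r,\qquad \gamma(\om+r)<Q-1-(\eta-1)r .
\end{equation}
Put $h=\gamma+g$. As $r\le1$, the first inequality gives $h<2$, so $g<1$. By \eqref{eq:id2}, $2g+2\sqrt{\eta g}\ge7$. Hence $\eta>1$ and $Q=h+2\sqrt{\eta g}\ge7$.
From \eqref{eq:two} we now deduce
\[
\frac{\eta+1}2\,\gamma(\om+r)<Q-1\qquad\text{and}\qquad \om+r>\frac{2\om}{2-\gamma},
\]
so that $g(\eta+1)+\gamma(Q-1)<2(Q-1)$. However, since $\gamma\ge h/2$,
\[
g(\eta+1)+\gamma(Q-1)=\frac{(Q-h)^2}4+h+\gamma(Q-2)\ge\frac{(Q-h)^2}4+\frac{hQ}2\ge\frac{Q^2}4 .
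\]
As $Q^2/4>2(Q-1)$ for $Q\ge7$, this is the final contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:main} and \ref{thm:above}]
Let $A\in\mathcal M^*$ satisfy $\omc(A)\ge\om$, and assume that $A$ is nondegenerate if $\om\le1$. By Theorem A and \eqref{eq:dani}, $h_A$ is at bounded distance from a template with
$x\to\infty$ and $\limsup x/t\le1/(1+\om)$, which is nondegenerate if $\om\le1$. These conditions define a Borel family which is closed under bounded perturbations.

We apply Proposition \ref{prop:upper} to the members of this family with an exponent $\om'<\om$, and let $\om'$ tend to $\om$. If $\om<\om_2$, their cost is at least $\kappa$, because $\gamma$ is
continuous from the left. If $\om\ge\om_2$, it is at least $\kappa_0$, because
\[
\eta+m-1-\kappa_0=m-2+(m\om-d+1)(1-1/\om)\ge0 .
\]
Theorem A and Lemmas \ref{lem:calc} and \ref{lem:equal} give the upper bounds.
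\end{proof}

\section{Lower bound for the Hausdorff dimension}

We construct nondegenerate templates with $\limsup x/t=1/(1+\om)$. Their cost is $\kappa$ if $\om<\om_2$, and is arbitrarily close to $\kappa_0$ if $\om\ge\om_2$. By Theorem A and
\eqref{eq:dani}, this completes the proofs of Theorems \ref{thm:main} and \ref{thm:above} and of Remark \ref{rem:level}.

Each template is defined on one period and extended to $t>0$ by $f(\rho t)=\rho f(t)$, where $0<\rho<1$. It is then restricted to $[1,\infty)$. We normalize $C$ by $C(0)=0$, so that
$C(\rho t)=\rho C(t)$. If $c$ is nondecreasing on some interval $[u,u/\rho]$, then $C$ is convex there, and $\cost(f)=C(u)/u$.

\subsection{Exponents greater than one}

If $\om<\om_2$, let $(\rho,\ell)$ maximize $\Gamma$ on $\mathcal R$. If $\om\ge\om_2$, let $\ell=0$ and let $\rho$ be small. In both cases
\begin{equation}\label{eq:feasible}
\rho\Bigl(1+\frac\eta{n-1}\Bigr)\le1-\ell .
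\end{equation}
In the first case this follows from $(n-1)\ell\le(m-1)(1-\rho)-\eta$ and $\eta>m-n$.

Put $t_0=(1+\om)\rho$, $u=\om+\rho-\ell$ and $t_1=1+\om-2\ell$. On $[t_0,t_1]$ let
\[
f_1=\max\{\rho,\ t-\om+\ell\},\qquad f_2=\min\Bigl\{t-\om\rho,\ \frac{mt-f_1}{d-1},\ 1-\ell\Bigr\}.
\]
On $[t_1,1+\om]$ let $f_1=f_2$ increase from $1-\ell$ to $1$ with slope $1/2$. Let $f_3=\dots=f_d$ be determined by $\sum f_i=mt$.

The coordinate $f_2$ first rises with slope $1$. It joins the top block at the height given by the left side of \eqref{eq:feasible}, and it does so before time $u$, since
$t_0+(1-\ell-\rho)\le u$. It leaves the top block at height $1-\ell$, at some time $\tau<t_1$, and is then constant until $f_1$ reaches it at $t_1$. So $F_2$ has slopes $0$ and $1$, in this
order, wherever $f_2<f_3$. Hence $f$ is a nondegenerate template. Moreover $y\ge\om x$, with equality at $t_0$.

The function $E$ is constant on $[t_0,\tau]$. We have $E'=G_2'$ on $[\tau,t_1]$ and $E'=m/2-1$ on $[t_1,1+\om]$. So $E$ increases over the period by
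$G(t_1)+(m-2)\ell=\eta+(n-2)\ell$, and
\[
C(u)=m(\om-\ell)+\frac{\rho\,(\eta+(n-2)\ell)}{1-\rho}+G_2(u),\qquad
G_2(u)=\bigl((n-1)\ell-(m-1)(\rho_0-\rho)\bigr)_+ .
\]
On $[u,u/\rho]$ the function $c$ takes some of the values $0$, $m-1$, $m$, $2m$, in this order. Hence $\cost(f)=C(u)/u$. If $\om<\om_2$, this equals $m-\Gamma(\rho,\ell)=\kappa$. If $\om\ge\om_2$,
it tends to $m-(m-1)\rho_0/\om=\kappa_0$ as $\rho\to0$.

\subsection{Exponents at most one}

Now $f_2$ may not have time to join the top block within one period, so we let several coordinates rise at once. Take $\rho=\sqrt{g/\kappa}$ and $u=\om+\rho$. By \eqref{eq:id1} and \eqref{eq:id2},
\begin{equation}\label{eq:param}
n=\kappa(\om+2\rho-1)\le2\kappa\rho,\qquad d=\kappa u^2/\om .
\end{equation}
For $i\in\Z$ put $\varphi_i(t)=\max\{\rho^i,\ t-\om\rho^{i-1}\}$. On $[u,u/\rho]$ we have $\varphi_0=1$, and $\varphi_i'=1$ for $i\ge1$. On this interval define $L(t)$ by
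\begin{equation}\label{eq:L}
(n-1)L+\sum_{i=0}^m\min\{L,\varphi_i\}=mt .
\end{equation}
Let $f(t)$ list in increasing order the $m+1$ numbers $\min\{L,\varphi_i\}$ together with $n-1$ copies of $L$. The slopes of $L$ have the form $(m-a)/(d-a-b)$ with $0\le a\le m$ and $b\in\{0,1\}$, so they
lie in $[0,1]$.

The preceding period uses $\varphi_1,\dots,\varphi_{m+1}$. So $f$ is continuous at $u$ provided that $L(u)\le\min\{\varphi_0(u),\varphi_{m+1}(u)\}=u-v$, where $v=\max\{u-1,\om\rho^m\}$. Since the left side of
\eqref{eq:L} increases with $L$, this amounts to
\begin{equation}\label{eq:junction}
dv+\sum_{i=0}^{m-1}(\om\rho^i-v)_+\le nu .
\end{equation}

Suppose first that $v=\om\rho^m$, so that $\om(1-\rho^m)\le1-\rho$. The left side of \eqref{eq:junction} equals $n\om\rho^m+\om(1-\rho^m)/(1-\rho)$. This is at most $n\om+1$ if $\rho\ge1/2$, and at most
$n\rho+2\om$ if $\rho\le1/2$. So \eqref{eq:junction} holds.

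Suppose next that $v=u-1$. The $i$-th term of the sum is at most $\rho^i(\om-v)=\rho^i(1-\rho)$, and it vanishes unless $\rho^i>v/\om$. So the sum is at most $1-\rho v/\om=(1-\rho)u/\om$. By \eqref{eq:param},
$nu-dv=\kappa\rho(1-\rho)u/\om$ and $\kappa\rho\ge1$. So \eqref{eq:junction} holds again.

Wherever $f_j<f_{j+1}$, the function $F_j$ is locally a sum of $j$ of the $\varphi_i$, so it is convex with integer slopes. Thus $f$ is a template. During one period the coordinate $\min\{L,\varphi_0\}$
passes from the top position to the bottom one. Hence every difference $f_{j+1}-f_j$ vanishes in every period, and $f$ is nondegenerate. Also
$\min\{\varphi_0,\varphi_1\}\le t/(1+\om)<mt/d\le L$. So $f_1\le t/(1+\om)$, with equality at $t=1+\om$.

Finally, on $[u,u/\rho]$ we have $c=\sum_{f_j>1}f_j'$. This is $0$ as long as $L\le1$, and afterwards it is $m$ minus the number of $i\in\{1,\dots,m\}$ with $\varphi_i<1$. So $c$ is nondecreasing, and its integral over the period is
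$G(u/\rho)=m\om/\rho-n$. Therefore
\[
\cost(f)=\frac{C(u)}u=\frac{m\om-n\rho}{(1-\rho)(\om+\rho)}=m-\Gamma(\rho,0)=\kappa .
\]

\subsection{Proof of Corollary \ref{cor:seven}}

Fix a small $\rho>0$ and take $\ell=(m-1)(\rho_0-\rho)/(n-1)$. As $\om\to1$, we have $1-\ell\to(m-1)\rho/(n-1)$. Letting first $\om\to1$ and then $\rho\to0$ in $\Gamma(\rho,\ell)$, we get
\[
\liminf_{\om\to1^+}\gamma\ge\frac{2(n-1)}{d-2}.
\]
On the other hand, $\gamma_0$ is continuous, and at $\om=1$ it equals $\frac12\bigl(m-\sqrt{m^2-n^2}\bigr)$. This is equivalent to $n^2/(4m)$ as $m\to\infty$. Since $n^2/4<2(n-1)$ for $3\le n\le6$, the corollary follows
from Theorem \ref{thm:above}. \qed

\end{document}
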